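\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Parabolic double phase equations with arbitrary gap]{H\"older regularity for parabolic double phase equations with smooth coefficients and arbitrary gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
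We prove that bounded weak solutions to
\[
\partial_t u-\dv\left(|Du|^{p-2}Du+a(z)|Du|^{q-2}Du\right)=f(z,Du)
\]
are locally H\"older continuous if $a\ge0$ is of class $C^s$ in space and $1<p\le q\le p+s$. Here $s$ is any positive number, $a$ is only measurable in time, and $f$ has natural growth. In particular, smooth coefficients require no relation between $p$ and $q$. A comparison principle holds in the same range. The range is optimal for every $s$, every $p$ and every dimension: if $q>p+s$, a smooth solution can develop a jump. Moreover, H\"older continuity cannot be improved to Lipschitz continuity. For large $q$, the gradient can blow up although $a$ is a polynomial in space and continuous in time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
We study bounded solutions to
\begin{equation}\label{eq:model}
\partial_t u-\dv\left(|Du|^{p-2}Du+a(z)|Du|^{q-2}Du\right)=f(z,Du)\quad\text{in }\Omega_T:=\Omega\times(0,T),
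\end{equation}
where $1<p\le q<\infty$ and $a\ge0$. The regularity theory of this equation rests on \emph{gap conditions}, that is, on upper bounds for $q-p$. Our aim is to decide when they are needed.
\begin{itemize}
\item[\textit{Q1.}] How large may $q-p$ be, in terms of the smoothness of $a$, if bounded solutions are to be continuous? Is any restriction needed when $a$ is smooth?
\item[\textit{Q2.}] Does the comparison principle hold in the same range, without monotonicity or continuity of $a$ in time?
\item[\textit{Q3.}] Are solutions Lipschitz continuous in space throughout that range?
\end{itemize}

The stationary problem goes back to Zhikov \cite{Zhi95}. If $a\in C^{0,\alpha}$ and $q\le p+\alpha$, bounded minimizers have H\"older continuous gradients \cite{CM15,BCM18}. For larger gaps there are counterexamples \cite{ELM04,BDS20}. The proofs use a dichotomy: on a ball of radius $r$, either $a\lesssim r^{q-p}$ or $a$ is comparable to a constant. For nonnegative smooth coefficients this dichotomy persists up to $q=p+2$, see \cite{BCFM24}. Beyond that it fails, already for $a=x_1^2$. Nevertheless, Borowski \cite{Bor25} discovered that there is no Lavrentiev gap if $a\in C^{k,\alpha}$ and $q\le p+k+\alpha$, and he asked whether a regularity theory exists in this range. His proof brings in Muckenhoupt weights. H\"older continuity of stationary solutions under a Muckenhoupt-type condition was then obtained in \cite{ADKO26}. For parabolic equations a Muckenhoupt condition alone is not enough, even in the linear case \cite{CS84}.

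For \eqref{eq:model}, Kim, Moring and S\"arki\"o \cite{KMS25} proved H\"older continuity of bounded solutions with $Du\in L^q$ when $f\equiv0$, $a\in C^{\alpha,\alpha/2}$ and $2\le p<q\le p+\alpha\le p+1$; see also \cite{BS22}. Higher integrability of the gradient under various gap conditions can be found in \cite{KKM23,SS26,Oh26a}. Sen and Siltakoski \cite{SS25} showed that continuous solutions are Lipschitz in space if $q\le p+1$ and $a$ is Lipschitz in space, continuous in time and almost nondecreasing in time. They left open the continuity of solutions for $p<2$, and the comparison principle without the monotonicity assumption. Oh \cite{Oh26b} removed the gap condition for $p\ge2$ when $a$ depends on time only. He also pointed out that none of the parabolic gap conditions was known to be sharp.

\subsection{Main results}
For $s>0$, let $m$ be the integer with $m<s\le m+1$ and write $C^s:=C^{m,s-m}$. Thus $s=1$ stands for Lipschitz continuity. We write $a\in L^\infty_tC^s_x$ if $a$ is bounded and measurable and $\esssup_t\|a(\cdot,t)\|_{C^s(B)}<\infty$ for each ball $B\Subset\Omega$. Set $H(z,\lambda):=\lambda^p+a(z)\lambda^q$. Our first result applies to all equations
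\begin{equation}\label{eq:general}
\partial_tu-\dv\mathcal A(z,u,Du)=f(z,u,Du)
\end{equation}
whose ingredients are Carath\'eodory functions such that, for some $0<\nu\le L$,
\begin{equation}\tag{S}\label{eq:S}
\mathcal A\cdot\xi\ge\nu H(z,|\xi|),\qquad
|\mathcal A|\le L\big(|\xi|^{p-1}+a(z)|\xi|^{q-1}\big),\qquad
|f|\le L\big(1+H(z,|\xi|)\big).
\end{equation}
Solutions are taken in the natural energy class, see Definition \ref{def:weak}.

\begin{thm}\label{thm:holder}
Let $s>0$, $1<p\le q\le p+s$ and $0\le a\in L^\infty_tC^s_x$. Assume \eqref{eq:S}, and let $u$ be a bounded weak solution to \eqref{eq:general} in $\Omega_T$. Then $u$ has a locally H\"older continuous representative. For all balls $B'\Subset B\Subset\Omega$ and all $t_*\in(0,T)$,
\[
|u(x,t)-u(y,\tau)|\le C\big(|x-y|+|t-\tau|\big)^\gamma\quad\text{for }(x,t),(y,\tau)\in B'\times(t_*,T).
\]
The exponent $\gamma>0$ depends only on $N,p,q,s,\nu,L,B,\|u\|_{L^\infty}$ and $\esssup_t\|a(\cdot,t)\|_{C^s(B)}$. The constant $C$ depends also on $B'$ and $t_*$.
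\end{thm}

\begin{cor}
If $0\le a\in C^\infty(\Omega_T)$ and \eqref{eq:S} holds, then bounded weak solutions to \eqref{eq:general} are locally H\"older continuous for all $1<p\le q<\infty$.
\end{cor}

The answer to \textit{Q2} is also positive.

\begin{thm}\label{thm:comparison}
Let $s,p,q$ and $a$ be as in Theorem \ref{thm:holder}, and let $f$ obey the bound in \eqref{eq:S}. Let $u$ be a bounded weak subsolution and $v$ a bounded weak supersolution to \eqref{eq:model}. Assume one of the following:
\begin{itemize}
\item[(a)] $f$ does not depend on the gradient;
\item[(b)] $f$ is continuous, and $Du$ or $Dv$ is bounded.
\end{itemize}
Suppose that for each $\varepsilon>0$ we have $u\le v+\varepsilon$ a.e.\ in some neighborhood of the parabolic boundary. Then $u\le v$ a.e.\ in $\Omega_T$.
\end{thm}

The next result completes the answer to \textit{Q1}: Theorem \ref{thm:holder} holds exactly for $q\le p+s$.

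\begin{thm}\label{thm:jump}
Let $s>0$, $p>1$, $q>p+s$ and $N=1$. There are a cylinder $\Omega_T$ with $0\in\Omega$, a coefficient $0\le a\in C(\overline{\Omega_T})\cap L^\infty_tC^s_x$, and a bounded weak solution $u\in C^\infty(\Omega_T)$ to \eqref{eq:model} with $f\equiv0$, such that $\lim_{t\uparrow T}u(\cdot,t)$ has a jump at $x=0$.
\end{thm}

Finally, the answer to \textit{Q3} is negative.

\begin{thm}\label{thm:blowup}
Let $p>1$, $N=1$, and let $q$ be sufficiently large. There are a cylinder $\Omega_T$, a coefficient $a\ge0$ which is a polynomial in $x$ with coefficients in $C([0,T])$, and a bounded weak solution $u\in C^\infty(\Omega_T)$ to \eqref{eq:model} with $f\equiv0$, such that $u_x$ is unbounded near a point of $\Omega\times\{T\}$.
\end{thm}

Both examples extend to every dimension by adding dummy variables.

\begin{rem}
(i) For $s\le1$, Theorem \ref{thm:holder} extends \cite{KMS25} to all $p>1$, including the mixed case $p<2<q$, and removes the regularity of $a$ in time. Its main content is the range $q>p+2$, where the classical dichotomy is lost. Applied to stationary solutions, it answers the $C^{0,\beta}$ part of the question in \cite{Bor25} for bounded minimizers when $q\le p+k+\alpha$.

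\smallskip\noindent
(ii) In \cite{SS25} the monotonicity of $a$ serves only to prove a comparison principle. Theorem \ref{thm:comparison} can be used in its place. In particular, the argument of \cite[Section 3]{SS25} that continuous weak solutions are viscosity solutions now applies for all $q\le p+s$, provided that $s\ge1$ and that $a$ and $f$ are continuous.

\smallskip\noindent
(iii) Theorems \ref{thm:jump} and \ref{thm:blowup} describe parabolic effects. A stationary solution in one dimension with $f\equiv0$ has constant flux, so it is Lipschitz whatever $a$ and $q$ are.

\smallskip\noindent
(iv) We do not decide whether gradient bounds hold for all $q$ when $a$ is smooth and independent of time. Nor do we prove that viscosity solutions are weak solutions for large gaps.
\end{rem}

The proof of Theorem \ref{thm:holder} has two parts. First, on a ball where $a$ is not small, some derivative of $a$ of order less than $q-p$ stays away from zero near each point. This controls the sublevel sets of $a$ at all smaller scales. The use of a dominating derivative is due to \cite{Bor25}. We need a version which is quantitative across scales, and it yields a Faber--Krahn inequality with the same exponent as for the $p$-Laplacian.

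Second, we do not freeze the coefficient. Each level of the solution gets its own measure of time. The reduction of oscillation combines the two alternatives of DiBenedetto \cite[Chapter III]{DiB93} with a shrinking lemma which is uniform in time. That lemma follows an idea of Chen and DiBenedetto \cite{CD92}. However, their logarithmic test function is tied to one exponent, and we replace it by an isoperimetric estimate. This allows singular and degenerate behavior to occur together; for Orlicz growth the two regimes are treated separately in \cite{HL15}.

The remaining sections have the following content.
\begin{itemize}
\item Section \ref{sec:prelim} contains the definitions and the estimates on a time slice.
\item Section \ref{sec:comparison} establishes a chain rule in the energy class and Theorem \ref{thm:comparison}.
\item Section \ref{sec:holder} proves Theorem \ref{thm:holder}.
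\item Sections \ref{sec:jump} and \ref{sec:blowup} construct the two examples. They are independent of the other sections.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{itemize}
\item $\Omega\subset\R^N$, $N\ge1$, is a bounded open set, $z=(x,t)$, and $D$ is the spatial gradient. Oscillations and infima of measurable functions are essential ones.
\item $W^H(\Omega_T)$ is the set of $u\in L^1(\Omega_T)$ that have a weak spatial gradient with $H(\cdot,|Du|)\in L^1(\Omega_T)$.
\item For a ball $B$ and $m<s\le m+1$, we set
\[
[b]_{s;B}:=\sup_{|e|=1}\ \sup_{x\ne y\in B}\frac{|\partial_e^mb(x)-\partial_e^mb(y)|}{|x-y|^{s-m}}.
\]
\end{itemize}

\begin{defn}\label{def:weak}
A function $u\in W^H(\Omega_T)\cap L^\infty(\Omega_T)$ is a \emph{bounded weak subsolution} to \eqref{eq:general} if
\[
\int_{\Omega_T}-u\,\partial_t\varphi+\mathcal A(z,u,Du)\cdot D\varphi-f(z,u,Du)\varphi\,dz\le0
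\]
for all $0\le\varphi\in C_0^\infty(\Omega_T)$. Supersolutions satisfy the reverse inequality, and solutions satisfy both.
\end{defn}

On a ball, $C^s$ embeds into $C^{s'}$ for $s'<s$. If $q=p$, then $H$ is comparable to $\lambda^p$, and we may replace $(a,q)$ by $(0,p+1)$ in $H$ and in \eqref{eq:S}. Therefore, in Sections \ref{sec:prelim}--\ref{sec:holder} we assume that
\[
s=q-p>0.
\]

\subsection{Sublevel sets of the coefficient}

\begin{lem}\label{lem:sublevel}
Let $B$ be a ball of radius $r$, let $0\le b\in C^s(B)$, and suppose that
\begin{equation}\label{eq:large}
M:=\sup_Bb>2(2r)^s[b]_{s;B}.
\end{equation}
Then for every ball $B'\subset B$ of radius $\rho$ and every $\varepsilon>0$,
\[
\big|\{x\in B':b(x)\le\varepsilon(\rho/r)^sM\}\big|\le C(N,s)\,\varepsilon^{1/s}|B'|.
\]
In particular, $\sup_{B'}b\ge c(N,s)(\rho/r)^sM$.
\end{lem}

\begin{proof}
We may assume that $r=M=1$ and $\varepsilon<1/32$. Let $P_x$ be the Taylor polynomial of $b$ of degree $m$ at $x\in B$. By \eqref{eq:large}, $|b-P_x|\le1/2$ in $B$, so that $1/2\le\sup_B|P_x|\le3/2$. All norms on polynomials of degree at most $m$ are equivalent. Hence the upper bound gives $|D^jb(x)|\le C$ for $j\le m$. Since $\sum_j2^j/j!<8$, the lower bound gives $j\le m$ and a unit vector $e$ with $|\partial_e^jb(x)|\ge1/16$. The function $\partial_e^jb$ has a modulus of continuity depending only on $N$ and $s$. Thus
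\[
|\partial_e^jb|\ge1/32\quad\text{in }B\cap B_{\rho_0}(x),\qquad\rho_0=\rho_0(N,s).
\]

We use the following fact, see \cite{CCW99}: if $j\ge1$ and $|g^{(j)}|\ge1/32$ on an interval, then $\ell:=|\{|g|\le\mu\}|\le C(j)\mu^{1/j}$. Indeed, this set contains $j+1$ points at mutual distances at least $\ell/(2j)$. The divided difference of $g$ at these points has modulus at least $1/(32\,j!)$ and at most $C\mu\ell^{-j}$.

Applying this on the chords parallel to $e$, and recalling that $j<s$, we obtain
\[
\big|\{b\le\varepsilon\rho^s\}\cap B'\cap B_{\rho_0}(x)\big|\le C\rho^{N-1}(\varepsilon\rho^s)^{1/j}\le C\varepsilon^{1/s}\rho^N .
\]
If $j=0$, the set on the left is empty. A bounded number of the balls $B_{\rho_0}(x)$ cover $B$, and the claim follows.
\end{proof}

The next inequality replaces the freezing of the coefficient. It is of the same type as the generalized Jensen inequality in \cite{ADKO26}, but it relates two scales and gains a power of the measure of the support.

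\begin{lem}\label{lem:jensen}
Let $B'\subset B$ be balls of radii $\rho$ and $r$. Let $0\le b\in C^s(B)$, $M:=\sup_Bb$, and let $\lambda\ge0$ satisfy $[b]_{s;B}(r\lambda)^s\le\Lambda$. Suppose that $0\le F\in L^1(B')$ vanishes outside $E\subset B'$, and that its mean $\bar F$ over $B'$ satisfies $\rho\bar F\ge r\lambda$. Then
\[
(1+M\lambda^s)\bar F^p\le C\Big(\frac{|E|}{|B'|}\Big)^{p-1}\fint_{B'}F^p+bF^q\,dx,\qquad C=C(N,p,q,\Lambda).
\]
\end{lem}

\begin{proof}
H\"older's inequality bounds $\bar F^p$ by the right-hand side. If \eqref{eq:large} fails, then $M\lambda^s\le2^{s+1}\Lambda$ and we are done. Otherwise put $M':=(\rho/r)^sM$. By Lemma \ref{lem:sublevel}, and since $s<q-1$,
\[
\int_E\Big(\frac{M'}b\Big)^{\frac1{q-1}}dx\le\int_0^\infty\min\big\{|E|,\,C\tau^{-\frac{q-1}s}|B'|\big\}\,d\tau\le C|B'|\Big(\frac{|E|}{|B'|}\Big)^{\frac{p-1}{q-1}}.
\]
H\"older's inequality now gives $M'\bar F^q\le C(|E|/|B'|)^{p-1}\fint_{B'}bF^q\,dx$. Finally, $M'\bar F^q=M(\rho\bar F/r)^s\bar F^p\ge M\lambda^s\bar F^p$.
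\end{proof}

\begin{lem}[Isoperimetric and Faber--Krahn inequalities]\label{lem:slice}
Let $0\le b\in C^s(B_1)$ with $[b]_{s;B_1}\le\Lambda$, and set $h(\lambda):=\lambda^p+\lambda^q\sup_{B_1}b$. Let $v\in W^{1,1}(B_1)$, $\mathcal H:=|Dv|^p+b|Dv|^q$ and $0<k'<k\le1$.
\begin{itemize}
\item[(a)] Let $1/2\le R\le1$. If both $\{v\le k'\}\cap B_R$ and $\{v\ge k\}\cap B_R$ have measure at least $\alpha$, then
\[
h(k-k')\le C(\alpha)|E|^{p-1}\int_E\mathcal H\,dx,\qquad E:=\{k'<v<k\}\cap B_R.
\]
\item[(b)] Let $0<R'<R\le1$, $A:=\{v<k\}\cap B_R$ and $A':=\{v<k'\}\cap B_{R'}$. Then
\[
|A'|\le C|A|^{p/N}\Big(\frac1{h(k-k')}\int_A\mathcal H\,dx+\frac{|A|}{(R-R')^p}\Big).
\]
\end{itemize}
The constants depend also on $N,p,q$ and $\Lambda$.
\end{lem}

\begin{proof}
Put $\lambda:=k-k'$ and $w:=\min\{(k-v)_+,\lambda\}$. In case (a), Poincar\'e's inequality gives $R\fint_{B_R}|Dw|\ge c(\alpha)\lambda$, where we may take $c(\alpha)\le1$. The claim follows from Lemma \ref{lem:jensen} with $F=|Dw|$ and with $c(\alpha)\lambda$ in place of $\lambda$.

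For (b), we may assume that $|A|>0$. Define $\rho_0$ by $|B_{\rho_0}|=2|A|$. If $\rho_0\ge R-R'$, the claim follows from $|A'|\le|A|$. Otherwise, let $x\in A'$ be a Lebesgue point of $w$ and put $\rho_i:=2^{-i}\rho_0$. We have $w(x)=\lambda$ and $\fint_{B_{\rho_0}(x)}w\le\lambda/2$. A telescoping sum and Poincar\'e's inequality yield
\[
\frac\lambda2\le C\sum_{i\ge0}\rho_i\fint_{B_{\rho_i}(x)}|Dw|\,dy.
\]
Hence, for a small constant $c$, some term of this sum is at least $\lambda_i:=c\,2^{-ip/q}\lambda$. For that $i$, Lemma \ref{lem:jensen} gives
\[
\fint_{B_{\rho_i}(x)}\chi_A\mathcal H\,dy\ge c\,\rho_i^{-p}h(\lambda_i)\ge c\,\rho_0^{-p}h(\lambda).
\]
The weak $(1,1)$ estimate for the maximal function implies $|A'|\le C\rho_0^p\,h(\lambda)^{-1}\int_A\mathcal H\,dx$.
\end{proof}

\section{Chain rule and comparison principle}\label{sec:comparison}

Steklov averages need not preserve $W^H$, see \cite[Section 3]{SS25}. As in \cite{BGS21}, we avoid this difficulty by mollifying in space first.

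\begin{lem}\label{lem:chain}
Let $0\le a\in L^\infty_tC^s_x$, $w\in W^H(\Omega_T)\cap L^\infty(\Omega_T)$ and $g\in L^1(\Omega_T)$. Let $G$ be a measurable vector field with $|G|\le C(P^{p-1}+aP^{q-1})$, where $P\ge0$ and $H(\cdot,P)\in L^1(\Omega_T)$. Suppose that
\begin{equation}\label{eq:distr}
\partial_tw-\dv G\le g\quad\text{in }\mathcal D'(\Omega_T).
\end{equation}
Let $\Psi\in C^1(\R)$ be nondecreasing, zero on $(-\infty,0]$ and smooth on $[0,\infty)$. Then for every Lipschitz $\zeta\ge0$ with compact support in $\Omega$,
\begin{equation}\label{eq:chain}
\frac d{dt}\int_\Omega\Psi(w)\zeta\,dx\le\int_\Omega-G\cdot D\big(\Psi'(w)\zeta\big)+g\Psi'(w)\zeta\,dx\quad\text{in }\mathcal D'(0,T).
\end{equation}
Equality in \eqref{eq:distr} implies equality in \eqref{eq:chain}.
\end{lem}

\begin{proof}
It suffices to treat smooth nondecreasing $\Psi$. The stated case follows by mollifying $\Psi$, since $Dw=0$ a.e.\ on $\{w=0\}$.

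\textbf{Step 1:} Let $0\le\chi\in C_0^\infty(0,T)$. Mollify \eqref{eq:distr} with even kernels, at scale $\delta$ in space and at scale $h$ in time, and multiply by $\Psi'(w_{\delta,h})\zeta\chi$. For fixed $\delta$, the functions $w_{\delta,h}$ and $Dw_{\delta,h}$ are bounded and converge in measure as $h\to0$, while $G_{\delta,h}$ and $g_{\delta,h}$ converge in $L^1_{\rm loc}$. With $\phi^\delta:=\Psi'(w_\delta)\zeta$ and $V^\delta:=(D\phi^\delta)_\delta$, we obtain
\begin{equation}\label{eq:mollified}
\int_{\Omega_T}-\Psi(w_\delta)\zeta\chi'+\chi\,G\cdot V^\delta-\chi\,g\,(\phi^\delta)_\delta\,dz\le0.
\end{equation}

\textbf{Step 2:} As $\delta\to0$, the first and last terms converge by dominated convergence. Moreover, $V^\delta\to D(\Psi'(w)\zeta)$ in $L^1$. Since $w$ is bounded,
\[
|V^\delta(x,t)|\le C(1+\lambda),\qquad\lambda:=\min\Big\{\frac1\delta,\ \fint_{B_{2\delta}(x)}|Dw(y,t)|\,dy\Big\}.
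\]
Lemma \ref{lem:jensen} with $B=B'=E=B_{2\delta}(x)$ and $b=a(\cdot,t)$ gives
\[
H(x,t,|V^\delta(x,t)|)\le C+C\fint_{B_{2\delta}(x)}H(y,t,|Dw(y,t)|)\,dy,
\]
with $C$ independent of $\delta$. The right-hand side converges in $L^1_{\rm loc}$. Therefore the functions $|G||V^\delta|\le CH(\cdot,P)+CH(\cdot,|V^\delta|)$ are locally uniformly integrable. By Vitali's theorem we can pass to the limit in \eqref{eq:mollified}. The case of equality is identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Fix $\varepsilon>0$ and put $w:=u-v-\varepsilon(1+t)$. Then $w_+$ vanishes near the parabolic boundary. It suffices to show that $w\le0$ in each cylinder $Q\Subset\Omega_T$ that is so large that $w_+$ also vanishes near the parabolic boundary of $Q$.

Let $A(z,\xi):=|\xi|^{p-2}\xi+a(z)|\xi|^{q-2}\xi$ and $G:=A(z,Du)-A(z,Dv)$, so that $G\cdot Dw\ge0$. We claim that for some $C_\varepsilon>0$,
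\begin{equation}\label{eq:fdiff}
f(z,Du)-f(z,Dv)\le\varepsilon+C_\varepsilon\,G\cdot Dw\quad\text{a.e.\ in }Q.
\end{equation}
This is clear in case (a). In case (b), let $P:=\max\{|Du|,|Dv|\}$. As one gradient is bounded, there is $R\ge1$ such that $G\cdot Dw\ge\frac12H(z,P)$ where $P\ge R$. At such points \eqref{eq:fdiff} follows from the growth of $f$. Where $P<R$, the function $f$ is bounded and uniformly continuous. So either the left-hand side of \eqref{eq:fdiff} is at most $\varepsilon$, or $|Dw|$, and with it $G\cdot Dw$, is bounded below by a positive constant. This proves \eqref{eq:fdiff}.

Thus $\partial_tw-\dv G\le C_\varepsilon G\cdot Dw$ in $Q$. Apply Lemma \ref{lem:chain} with $\Psi'(w)=(e^{C_\varepsilon w}-1)_+$ and with $\zeta=1$ on the support of $w_+$. We get
\[
\frac d{dt}\int\Psi(w)\,dx\le-C_\varepsilon\int_{\{w>0\}}G\cdot Dw\,dx\le0.
\]
Since $\Psi(w)=0$ at early times, $w\le0$ in $Q$. Now let $\varepsilon\to0$.
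\end{proof}

\section{Bounded solutions are H\"older continuous}\label{sec:holder}

\subsection{Normalization and energy estimate}
Let $u$ and $B$ be as in Theorem \ref{thm:holder}. Put
\[
\omega_0:=1+2\|u\|_{L^\infty},\qquad\Lambda:=\omega_0^s\esssup_t\,[a(\cdot,t)]_{s;B}.
\]
Constants in this section may depend on the \emph{data} $N,p,q,\nu,L,\omega_0,\Lambda$. A number $\eta\in(0,1/2)$ will be fixed in Proposition \ref{prop:reduction}, and the constants chosen before do not depend on it.

Suppose that $\osc u\le\omega\le\omega_0$ in a cylinder $B_r(x_0)\times(t_0-\ell,t_0)\subset B\times(0,T)$, and that $r\le\eta\omega$. With the infimum taken over this cylinder, define
\[
v(x,t):=\frac{u(x_0+rx,t_0+\omega^{2-p}r^pt)-\inf u}\omega,\qquad
b(x,t):=\Big(\frac\omega r\Big)^sa(x_0+rx,t_0+\omega^{2-p}r^pt).
\]
Write $\mathcal H:=|Dv|^p+b|Dv|^q$. In a cylinder $B_1\times I$, where $I$ is an interval ending at $0$, we then have
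\begin{equation}\label{eq:normalized}
\begin{gathered}
\partial_tv-\dv G=g,\qquad0\le v\le1,\qquad[b(\cdot,t)]_{s;B_1}\le\Lambda,\\
G\cdot Dv\ge\nu\mathcal H,\qquad|G|\le L\big(|Dv|^{p-1}+b|Dv|^{q-1}\big),\qquad|g|\le L\omega_0(\eta^p+\mathcal H).
\end{gathered}
\end{equation}
The function $1-v$ satisfies the same conditions. To a level $k\in(0,1]$ we attach a measure $\tau_k$ on the time axis:
\[
\theta_k(t):=k^{p-2}+k^{q-2}\sup_{B_1}b(\cdot,t),\qquad\tau_k(J):=\int_J\theta_k\,dt.
\]
Observe that
\begin{equation}\label{eq:clocks}
k^q\theta_1\le\theta_k\le k^{-1}\theta_1 .
\end{equation}

Let $k_0:=\min\{1/2,\nu/(4L\omega_0)\}$. In Lemmas \ref{lem:persist}--\ref{lem:expand}, all levels at which $v$ is truncated are assumed to lie in $[\eta,k_0]$. For such a level, put $V_k:=(1-v/k)_+$. Let $0\le\zeta\le1$ be a cutoff function in $B_1$ with $|D\zeta|\le\Gamma$, where $\Gamma\ge1$. By Lemma \ref{lem:chain},
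\[
\frac d{dt}\int V_k^2\zeta^q\,dx=\frac2{k^2}\int_{\{v<k\}}-\zeta^qG\cdot Dv+qkV_k\zeta^{q-1}G\cdot D\zeta-kV_k\zeta^qg\,dx.
\]
We have $k|g|\le\frac\nu4(k^p+\mathcal H)$. Young's inequality therefore gives
\begin{equation}\label{eq:energy}
\frac d{dt}\int V_k^2\zeta^q\,dx+\frac\nu{k^2}\int_{\{v<k\}}\mathcal H\zeta^q\,dx\le C\Gamma^q\theta_k(t)\,\big|\{v(\cdot,t)<k\}\cap\spt\zeta\big|.
\end{equation}
We call $t$ a \emph{good time} if it is a Lebesgue point of $t\mapsto v(\cdot,t)\in L^1(B_1)$. Almost every time is good. At a good time, each integral $\int V_k^2\zeta^q\,dx$ agrees with its absolutely continuous representative. A \emph{terminal part} of an interval is a subinterval with the same right endpoint.

\subsection{Expansion of positivity}

\begin{lem}\label{lem:persist}
For $\alpha\in(0,1]$ there are $\delta_1,\beta\in(0,1)$ with the following property. If $t_1<t_2$ are good times, $\tau_k((t_1,t_2))\le\delta_1$ and $|\{v(\cdot,t_1)\ge k\}\cap B_{1/2}|\ge\alpha$, then
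\[
|\{v(\cdot,t_2)\ge\beta k\}\cap B_{3/4}|\ge\alpha/2.
\]
\end{lem}

\begin{proof}
Take $\zeta=1$ in $B_{1/2}$ with support in $\overline B_{3/4}$. Let $Z:=\int\zeta^q\,dx$, and let $X$ be the measure to be estimated. By \eqref{eq:energy},
\[
Z-X-2\beta Z\le\int V_k^2(x,t_2)\zeta^q\,dx\le Z-\alpha+C\delta_1 .
\]
Choose $\beta$ and $\delta_1$ so that $2\beta Z+C\delta_1\le\alpha/2$.
\end{proof}

\begin{lem}\label{lem:degiorgi}
Let $J\subset I$ be an interval.
\begin{itemize}
\item[(a)] For $\delta\in(0,1]$ there is $\mu(\delta)\in(0,1)$ with the following property. If
\[
\tau_k(J)=\delta\quad\text{and}\quad\int_J|\{v(\cdot,t)<k\}\cap B_{1/2}|\,d\tau_k\le\mu(\delta),
\]
then $v\ge k/2$ a.e.\ in $B_{1/4}\times J'$, where $J'$ is the terminal part of $J$ with $\tau_k(J')=\delta/2$.
\item[(b)] There is $\delta_0\in(0,1)$ with the following property. If $J$ starts at a good time $t_1$, $v(\cdot,t_1)\ge k$ a.e.\ in $B_{1/4}$ and $\tau_k(J)\le\delta_0$, then $v\ge k/2$ a.e.\ in $B_{1/8}\times J$.
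\end{itemize}
\end{lem}

\begin{proof}
Let $l_j:=k(1+2^{-j})/2$. In case (a), let $R_j:=(1+2^{-j})/4$, and let $J_j$ be the terminal part of $J$ with $\tau_k(J_j)=\delta(1+2^{-j})/2$. In case (b), let $R_j:=(1+2^{-j})/8$ and $J_j:=J$. Put
\[
A_j(t):=\{v(\cdot,t)<l_j\}\cap B_{R_j},\qquad Y_j:=\int_{J_j}|A_j(t)|\,d\tau_k .
\]
Use \eqref{eq:energy} at the level $l_j$ with a cutoff between $B_{R_{j+1}}$ and $B_{R_j}$. In case (a), multiply it by a function $\chi(t)$ which vanishes at the start of $J_j$, equals $1$ on $J_{j+1}$ and satisfies $0\le\chi'\le2^{j+2}\theta_k/\delta$. In case (b), the initial term vanishes. Since $\theta_{l_j}$ is comparable to $\theta_k$ and $V_{l_j}\ge2^{-j-2}$ on $A_{j+1}$, we obtain
\[
\esssup_{J_{j+1}}|A_{j+1}|+\frac1{k^2}\int_{J_{j+1}}\int_{A_{j+1}}\mathcal H\,dx\,dt\le C^{j+1}Y_j .
\]
Here $C$ depends on $\delta$ in case (a) only. On a.e.\ time slice, Lemma \ref{lem:slice}(b) and $h(k)=k^2\theta_k$ give
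\[
\theta_k|A_{j+2}|\le C^{j+1}|A_{j+1}|^{p/N}\Big(\frac1{k^2}\int_{A_{j+1}}\mathcal H\,dx+\theta_k|A_{j+1}|\Big).
\]
Integrating in time, we find $Y_{j+2}\le C^{j+1}Y_j^{1+p/N}$. Hence $Y_{2j}\to0$ if $Y_0$ is small enough, see \cite[Chapter I, Lemma 4.1]{DiB93}. Finally, $Y_0\le\mu(\delta)$ in case (a), and $Y_0\le|B_1|\delta_0$ in case (b).
\end{proof}

The following lemma is the main step. It needs only a lower bound for the measures $\tau_{k'}$, so it does not distinguish between singular and degenerate behavior.

\begin{lem}\label{lem:expand}
For $\alpha,\delta\in(0,1]$ there is $\varepsilon=\varepsilon(\alpha,\delta)\in(0,1)$ with the following property. Let $J$ be a terminal part of $I$ such that
\[
|\{v(\cdot,t)\ge k\}\cap B_{3/4}|\ge\alpha\quad\text{for a.e.\ }t\in J.
\]
Suppose that there is a function $\vartheta\ge0$ on $J$ with
\[
\int_J\vartheta\,dt\ge\delta\quad\text{and}\quad\vartheta\le\theta_{k'}\ \text{ for all }k'\in[\varepsilon k,k].
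\]
Then $v\ge\varepsilon k/2$ a.e.\ in $B_{1/4}\times J'$, where $J'$ is a terminal part of $J$ with $\tau_{\varepsilon k}(J')=\delta/4$.
\end{lem}

\begin{proof}
\textbf{Step 1:} Let $\mu:=\mu(\delta/2)$ be given by Lemma \ref{lem:degiorgi}, and let $\zeta:=\min\{1,(7-8|x|)_+\}$. Fix $R\in(3/4,7/8)$ with $|B_{7/8}\setminus B_R|\le\mu/4$. Then $\zeta\ge c(\mu)>0$ in $B_R$. For a number $0<\sigma<\min\{\mu/10,|B_1|\}$ to be chosen, set
\[
n:=\Big\lceil\frac{|B_1|}\sigma\Big\rceil,\qquad\kappa:=\frac\sigma{2|B_1|},\qquad l_j:=\kappa^jk,\qquad\varepsilon:=\kappa^n.
\]
Take terminal parts $J=J_0\supset J_1\supset\dots\supset J_n$ with $\int_{J_j\setminus J_{j+1}}\vartheta\,dt=\delta/(2n)$. The numbers
\[
Y_j:=\esssup_{t\in J_j}\int_{\{v(\cdot,t)<l_j\}}\zeta^q\,dx
\]
are nonincreasing, and $Y_0\le|B_1|$. We claim that if $\sigma$ is small, depending only on the data, $\alpha$ and $\delta$, then for $j<n$,
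\begin{equation}\label{eq:claim}
Y_j>\mu\quad\Longrightarrow\quad Y_{j+1}\le Y_j-\sigma.
\end{equation}
By the choice of $n$, this forces $Y_n\le\mu$. Since $\tau_{\varepsilon k}(J_n)\ge\delta/2$, the lemma then follows from Lemma \ref{lem:degiorgi}(a), applied on the terminal part of $J_n$ of $\tau_{\varepsilon k}$-measure $\delta/2$.

\textbf{Step 2:} Suppose that $Y_j>\mu$, and let $\Phi(t):=\int V_{l_j}^2\zeta^q\,dx$. Then $\Phi\le Y_j$ in $J_j$. Consider a.e.\ time $t\in J_j$ at which $\Phi(t)>Y_j-2\sigma$. At such a time,
\[
\int_{\{v<l_j\}}(1-V_{l_j}^2)\zeta^q\,dx\le2\sigma.
\]
Since $1-V_{l_j}^2\ge3/4$ where $v>l_j/2$, it follows that
\[
\int_{\{l_j/2<v<l_j\}}\zeta^q\,dx\le3\sigma,\qquad\int_{\{v\le l_j/2\}}\zeta^q\,dx\ge\Phi(t)-3\sigma\ge\frac\mu2 .
\]
So within $B_R$, the set $\{v\le l_j/2\}$ has measure at least $\mu/4$, the set $\{v\ge l_j\}$ has measure at least $\alpha$, and the layer $E$ between them has measure at most $C\sigma$. Lemma \ref{lem:slice}(a) gives
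\[
\int_E\mathcal H\zeta^q\,dx\ge c\,\sigma^{1-p}\,l_j^2\,\theta_{l_j}(t).
\]
We insert this in \eqref{eq:energy}. For small $\sigma$, and with $c_1>0$ independent of $\sigma$,
\[
\Phi'(t)\le(C-2c_1\sigma^{1-p})\theta_{l_j}(t)\le-c_1\sigma^{1-p}\vartheta(t).
\]

\textbf{Step 3:} The absolutely continuous function $(\Phi-Y_j+2\sigma)_+$ is at most $2\sigma$ in $J_j$. By Step 2, it decreases at rate at least $c_1\sigma^{1-p}\vartheta$ while it is positive. Since $n\le2|B_1|/\sigma$ and $p>1$,
\[
c_1\sigma^{1-p}\int_{J_j\setminus J_{j+1}}\vartheta\,dt\ge\frac{c_1\delta}{4|B_1|}\,\sigma^{2-p}>2\sigma
\]
for small $\sigma$. Hence $\Phi\le Y_j-2\sigma$ in $J_{j+1}$. Finally, $V_{l_j}^2\ge1-2\kappa$ where $v<l_{j+1}$. Therefore $Y_{j+1}\le Y_j-2\sigma+2\kappa|B_1|=Y_j-\sigma$, which is \eqref{eq:claim}.
\end{proof}

\subsection{Reduction of oscillation}

\begin{prop}\label{prop:reduction}
There are $K\ge1$ and $\eta\in(0,1/2)$, depending only on the data, with the following property. If \eqref{eq:normalized} holds in $B_1\times I$ and $\tau_1(I)=K$, then
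\[
\osc_{B_{1/8}\times I^*}v\le1-\eta,
\]
where $I^*$ is the terminal part of $I$ with $\tau_1(I^*)=\eta$.
\end{prop}

\begin{proof}
Write $\theta_k=S_k+D_k$. Here $S_k$ collects those of the two terms of $\theta_k$ in which the power of $k$ is nonpositive, and $D_k$ collects the others. Either part may be zero. Then $S_k$ is nonincreasing in $k$, and $D_k\le k^e\theta_1$ for some $e=e(p,q)>0$. We choose the constants in the following order.
\begin{itemize}
\item $\alpha:=\min\{\mu(1),|B_{1/2}|/2\}$, and $\delta_1,\beta$ are given by Lemma \ref{lem:persist}.
\item $\delta:=\frac12\min\{\delta_0,\delta_1\}$, and $\varepsilon:=\varepsilon(\alpha/2,\delta/2)$ is given by Lemma \ref{lem:expand}.
\item $k_1\in(0,k_0]$ satisfies $k_1^ek_0^{-q}\le\delta$, and $K:=k_0^{-q}+(\varepsilon\beta k_1)^{-q}$.
\item $k_2\in(0,k_1/2]$ satisfies $k_2^eK\le\delta$, and $\eta:=\varepsilon\beta k_2\delta/8$.
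\end{itemize}
All levels used below lie in $[\eta,k_0]$. In each of three cases we find a level $k\ge\varepsilon\beta k_2$ and a terminal part $J'$ of $I$ with $\tau_k(J')\ge\delta/8$, such that $v\ge k/2$ or $1-v\ge k/2$ a.e.\ in $B_{1/8}\times J'$. By \eqref{eq:clocks} we have $\tau_1(J')\ge\eta$, so this proves the proposition.

\textbf{Case 1:} $\int_IS_{k_2}\,dt>\delta$. Choose a good time $t_1$ such that $J:=(t_1,0)$ satisfies $\delta/2\le\int_JS_{k_2}\,dt\le\delta$. Then $\tau_{k_2}(J)\le\delta+k_2^eK\le\delta_1$. After replacing $v$ by $1-v$ if necessary, $|\{v(\cdot,t_1)\ge1/2\}\cap B_{1/2}|\ge\alpha$. Lemma \ref{lem:persist} at the level $k_2$ gives
\[
|\{v(\cdot,t)\ge\beta k_2\}\cap B_{3/4}|\ge\alpha/2\quad\text{for a.e.\ }t\in J.
\]
We conclude by Lemma \ref{lem:expand} at the level $\beta k_2$, with $\vartheta=S_{k_2}$.

From now on let $\int_IS_{k_2}\,dt\le\delta$. Call an interval $J\subset I$ a \emph{unit interval} if $\tau_{k_0}(J)=1$. Such intervals exist, and satisfy $\tau_1(J)\le k_0^{-q}$, by \eqref{eq:clocks}. The choice of $k_1$ and $k_2$ gives
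\begin{equation}\label{eq:slow}
\tau_{k_2}(I)\le\delta_0,\qquad\tau_{k_1}(J)\le\delta_1\quad\text{for every unit interval }J.
\end{equation}

\textbf{Case 2:} Some unit interval $J$ satisfies $\int_J|\{v(\cdot,t)<k_0\}\cap B_{1/2}|\,d\tau_{k_0}\le\alpha$. By Lemma \ref{lem:degiorgi}(a), there is a good time $t_1$ with $\tau_{k_0}((t_1,0))\ge1/4$ and $v(\cdot,t_1)\ge k_0/2\ge k_2$ a.e.\ in $B_{1/4}$. By \eqref{eq:slow} and Lemma \ref{lem:degiorgi}(b), $v\ge k_2/2\ge\eta$ a.e.\ in $B_{1/8}\times(t_1,0)$. In this case the conclusion of the proposition follows directly, because $\tau_1((t_1,0))\ge k_0/4\ge\eta$.

\textbf{Case 3:} No unit interval is as in Case 2. Then every unit interval contains a good time at which $|\{v<k_0\}\cap B_{1/2}|>\alpha$. At that time $|\{1-v\ge k_1\}\cap B_{1/2}|>\alpha$. Let $I_1$ be obtained from $I$ by removing the initial unit interval. Every $t\in I_1$ is the right endpoint of a unit interval. So \eqref{eq:slow} and Lemma \ref{lem:persist} give
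\[
|\{1-v(\cdot,t)\ge\beta k_1\}\cap B_{3/4}|\ge\alpha/2\quad\text{for a.e.\ }t\in I_1.
\]
Let $\vartheta:=(\varepsilon\beta k_1)^q\theta_1$. By \eqref{eq:clocks}, $\vartheta\le\theta_{k'}$ for $k'\ge\varepsilon\beta k_1$. By the choice of $K$, $\int_{I_1}\vartheta\,dt\ge1$. We conclude by Lemma \ref{lem:expand}, applied to $1-v$ at the level $\beta k_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Fix $x_0\in B'$ and $t_0\in[t_*,T]$. In the original variables, the measure $\tau_1$ has the density
\[
\Theta(r,\omega,t):=\omega^{p-2}r^{-p}+\omega^{q-2}r^{-q}\sup_{B_r(x_0)}a(\cdot,t).
\]
For $\lambda\in(0,1)$ and $\omega/2\le\omega'\le\omega\le\omega_0$ we have
\begin{equation}\label{eq:nested}
\Theta(\lambda r,\omega',t)\ge c_2\lambda^{-p}\,\Theta(r,\omega,t),
\end{equation}
with $c_2>0$ depending only on the data. Indeed, if $a(\cdot,t)$ satisfies \eqref{eq:large} in $B_r(x_0)$, this follows from the last assertion of Lemma \ref{lem:sublevel}, since $s-q=-p$. Otherwise the second term of $\Theta(r,\omega,t)$ is at most $2^{s+1}\Lambda$ times the first.

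Fix $\lambda\le1/8$ with $c_2\lambda^{-p}\eta\ge K$. Choose $r_0\le\eta$, independently of $(x_0,t_0)$, so that $B_{r_0}(x_0)\subset B$ and $K\omega_0^{2-p}r_0^p<t_*$. Put $r_j:=\lambda^jr_0$ and $\omega_j:=(1-\eta)^j\omega_0$, so that $r_j\le\eta\omega_j$. Define
\[
Q_j:=B_{r_j}(x_0)\times(t_0-\ell_j,t_0),\qquad\text{where }\int_{t_0-\ell_j}^{t_0}\Theta(r_j,\omega_j,t)\,dt=K.
\]
Then $Q_0\subset B\times(0,T)$ and $\osc_{Q_0}u\le\omega_0$. If $\osc_{Q_j}u\le\omega_j$, Proposition \ref{prop:reduction} gives $\osc u\le\omega_{j+1}$ in a smaller cylinder, which contains $Q_{j+1}$ by \eqref{eq:nested}. Hence $\osc_{Q_j}u\le\omega_j$ for all $j$.

Since $r_j\le\omega_j\le\omega_0$, we have $\Theta(r_j,\omega_j,\cdot)\le Cr_j^{-q-1}$, and so $\ell_j\ge cr_j^{q+1}$. It follows that for all small $\rho$,
\[
\osc_{B_\rho(x_0)\times(t_0-\rho,t_0)}u\le C\rho^\gamma,\qquad\gamma:=\frac{\log(1-\eta)}{(q+1)\log\lambda}.
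\]
This estimate is uniform in $(x_0,t_0)$, which proves the theorem.
\end{proof}

\section{Formation of a jump when \texorpdfstring{$q>p+s$}{q>p+s}}\label{sec:jump}

From now on $N=1$ and $f\equiv0$. Both examples use a primitive of the solution. If $U$ is smooth and
\begin{equation}\label{eq:primitive}
U_{xx}>0,\qquad U_t=U_{xx}^{p-1}+a\,U_{xx}^{q-1},
\end{equation}
then $u=U_x$ solves \eqref{eq:model}. In this section we prescribe $U$ and solve \eqref{eq:primitive} for $a$.

\begin{proof}[Proof of Theorem \ref{thm:jump}]
We work with $t<0$ and let the jump form at $t=0$. Recall that $m<s\le m+1$. Since $q-p>s$, we can fix $\kappa\in(1/2,1)$ so close to $1$ that
\begin{equation}\label{eq:kappa}
\kappa(q-1)-\mu-(1-\kappa)(m+1)\ge s,\qquad\text{where }\mu:=\frac{p-1}\kappa.
\end{equation}
Take smooth even functions $\phi_1,\phi_2$ with $\phi_1''\ge0$ and $\phi_2''>0$, such that $\phi_1(y)=|y|$ and $\phi_2(y)=|y|^{2-\kappa}$ for $|y|\ge1$. Write $r:=|t|^{1/p}$ and $d:=|x|+r$, and consider only points with $d\le1$. For a large constant $K$, define
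\[
U:=W+E,\qquad W:=r\phi_1\Big(\frac xr\Big)+r^{2-\kappa}\phi_2\Big(\frac xr\Big),\qquad
E:=K\int_{-1}^t\big(x^2+|\tau|^{2\kappa/p}\big)^{-\mu/2}d\tau.
\]

\textbf{Step 1:} The function $W$ does not depend on $t$ where $|x|\ge r$, and $|dr/dt|=r^{1-p}/p$. Hence, with constants independent of $K$,
\begin{equation}\label{eq:W}
W_{xx}\ge cd^{-\kappa},\qquad|\partial_x^jW_{xx}|\le C_jd^{-1-j},\qquad|\partial_x^jW_t|\le C_jd^{1-p-j}\qquad(j\ge0).
\end{equation}
Since $d\le|x|+r^\kappa\le2d^\kappa$,
\begin{equation}\label{eq:Et}
E_t\ge cKd^{1-p},\qquad|\partial_x^jE_t|\le C_jKd^{-\mu-j}\qquad(j\ge0).
\end{equation}
The substitution $\varrho=|\tau|^{1/p}$ and the identity $\varrho^{p-1}=(\varrho^\kappa)^\mu$ give
\begin{equation}\label{eq:E}
|\partial_x^jE|\le C_jK\int_r^1(|x|+\varrho^\kappa)^{-j}\,d\varrho\le C_jKd^{1/\kappa-j}\qquad(j\ge2).
\end{equation}
For $j=1$ the same integrand is dominated by $\varrho^{-\kappa}$. So $E_x$ is bounded and continuous up to $t=0$.

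Note that $2-1/\kappa<\kappa$. By \eqref{eq:W} and \eqref{eq:E}, the function $w:=U_{xx}$ satisfies
\[
cd^{-\kappa}\le w\le Cd^{-1}\quad\text{when }d\le d_0(K),
\]
with $c$ and $C$ independent of $K$. By \eqref{eq:W} and \eqref{eq:Et}, we can now fix $K$ so large that $U_t>w^{p-1}$ when $d\le d_0$. In the cylinder $\{|x|<d_0/2,\ 0<r<d_0/2\}$ define
\[
a:=U_t\,w^{1-q}-w^{p-q}>0.
\]
Then \eqref{eq:primitive} holds.

\textbf{Step 2:} We have $|\partial_x^jw|\le C_jd^{-1-j}\le C_jw\,d^{-j-(1-\kappa)}$. By the chain rule, $|\partial_x^j(w^\beta)|\le C_{j,\beta}\,w^\beta d^{-j-(1-\kappa)j}$ for every real $\beta$. Also $|\partial_x^jU_t|\le C_jd^{-\mu-j}$. Using $\kappa(q-p)\ge\kappa(q-1)-\mu$ and \eqref{eq:kappa}, we obtain
\[
|\partial_x^ja|\le Cd^{\kappa(q-1)-\mu-j-(1-\kappa)j}\le Cd^{s-j}\quad\text{for }0\le j\le m+1.
\]
So the derivatives of order at most $m$ are bounded, and $|\partial_x^{m+1}a|\le C|x|^{s-m-1}$. Hence $a(\cdot,t)$ is bounded in $C^s$ uniformly in $t$. The formula for $a$ extends continuously to $t=0$ when $x\ne0$, and $a\le Cd^s$ gives continuity at the origin.

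\textbf{Step 3:} The solution
\[
u=U_x=\phi_1'(x/r)+r^{1-\kappa}\phi_2'(x/r)+E_x
\]
is bounded. As $t\uparrow0$, it converges to the sum of $\sgn x$ and a continuous function. Its energy is finite, because
\[
\int H(z,u_x)\,dx=\int u_xU_t\,dx\le C\sup_xU_t\le Cr^{1-p}=C|t|^{1/p-1}
\]
is integrable in time. A translation in time completes the proof.
\end{proof}

\section{Gradient blow-up with a polynomial coefficient}\label{sec:blowup}

For $a=(x-z)^n$ and large flux, the gradient of a stationary solution is close to a multiple of $|x-z|^{-n/(q-1)}$. We show that moving the zero $z$ reproduces this profile at the new zero with a \emph{larger} multiple, and then we iterate. The gain comes from a sweeping of mass for large $q$, like the one in the mesa limit of the porous medium equation \cite{CF87}.

We first fix some constants. For $\delta\in(0,1)$ let
\[
F(y):=\frac{|y|^{2-\delta}}{(2-\delta)(1-\delta)},\qquad\text{so that }F''=|y|^{-\delta}.
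\]
For $\delta=1/2$, the function $g:=F(\cdot-1)-F$ satisfies $g(5)<g(1)$ and $g(-A)=O(\sqrt A)$. So the value at $1$ of the chord of $g$ over $[-A,5]$ tends to $g(5)$ as $A\to\infty$. Fix $A\ge5$ for which this value is less than $g(1)$. By continuity, there are $\Gamma>1$, $\rho\in(0,1/A)$, $c_0\in(0,1)$ and $C_0$ such that the following holds for all $\delta$ near $1/2$. If $\ell$ is the affine function for which
\[
\psi:=\Gamma^2F(\cdot-1)-F-\ell
\]
vanishes at $-A$ and at $5$, then
\begin{equation}\label{eq:psi}
\psi\le C_0\ \text{ in }[-A,5],\qquad\psi\ge c_0\ \text{ in }J:=[1-\rho A,1+\rho A].
\end{equation}
Put $\eta:=c_0/8$. Given $q$, let $n$ be an even integer with $|n-(q-1)/2|\le1$, and set $\delta:=n/(q-1)$. We take $q>\max\{p,2\}$ so large that \eqref{eq:psi} holds and
\begin{equation}\label{eq:qlarge}
\xi:=C_0\Gamma^{1-q}\le\frac{\eta\rho^2}4,\qquad\Gamma^{p-q}\rho^{-\delta(p-1)}\le1.
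\end{equation}
Let $S:=C_0\Gamma^{-2(q-1)}$. We call a function \emph{$\eta$-convex} on an interval if it differs there from a convex function by at most $\eta$.

\begin{lem}\label{lem:step}
There is $\varepsilon_*>0$ with the following property. Let $0<\varepsilon\le\varepsilon_*$, and let $U$ be a smooth solution to
\begin{equation}\label{eq:step}
U_{yy}>0,\qquad U_t=\varepsilon U_{yy}^{p-1}+\big((y-1)^n+\varepsilon_*\big)U_{yy}^{q-1}\quad\text{in }[-A,A]\times[0,S].
\end{equation}
If $U(\cdot,0)-F$ is $\eta$-convex on $[-A,A]$, then
\[
y\mapsto\frac{U(1+\rho y,S)}{\Gamma\rho^{2-\delta}}-F(y)\quad\text{is $\eta/2$-convex on }[-A,A].
\]
\end{lem}

\begin{proof}
For $i=1,2$, define $w_i(y)>0$ and $V_i$ by
\[
\varepsilon w_i^{p-1}+\big((y-1)^n+\varepsilon_*\big)w_i^{q-1}=\Gamma^{i(q-1)},\qquad V_i''=w_i,\qquad V_i(1)=V_i'(1)=0.
\]
Then $w_i\le\Gamma^i|y-1|^{-\delta}$, and $w_i$ converges a.e.\ to this bound as $\varepsilon_*\to0$. Fix $\varepsilon_*$ so small that
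\begin{equation}\label{eq:Vi}
|V_i-\Gamma^iF(\cdot-1)|\le\eta\rho^2/4\quad\text{in }[-A,A].
\end{equation}
The sum of $V_i+\Gamma^{i(q-1)}t$ and any affine function of $y$ solves \eqref{eq:step}. The difference of two solutions obeys the maximum principle, since it solves an equation $Z_t=c(y,t)Z_{yy}$ with $c>0$. Note also that $U_t>0$.

\textbf{Step 1:} We show that
\begin{equation}\label{eq:rise}
U(\cdot,S)\ge U(\cdot,0)+c_0/2\quad\text{in }J.
\end{equation}
Let $y_0\in J$. By $\eta$-convexity there is an affine function $\ell_0$ with
\[
U(\cdot,0)\ge F+\ell_0-\eta\ \text{ in }[-A,A],\qquad U(y_0,0)\le F(y_0)+\ell_0(y_0)+\eta.
\]
Consider the solution $\underline U:=V_2-\ell+\ell_0+\Gamma^{2(q-1)}t-C_0-2\eta$. By \eqref{eq:Vi},
\[
\underline U\le F+\ell_0-\eta+\big(\psi+\Gamma^{2(q-1)}t-C_0\big).
\]
The bracket is nonpositive on the parabolic boundary of $[-A,5]\times[0,S]$. Since $U$ increases in time, $\underline U\le U$ on that boundary, and hence in the whole rectangle. By \eqref{eq:Vi} and \eqref{eq:psi},
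\[
U(y_0,S)\ge F(y_0)+\ell_0(y_0)+\psi(y_0)-3\eta\ge U(y_0,0)+c_0-4\eta.
\]
This is \eqref{eq:rise}.

\textbf{Step 2:} Let $[y_1,y_2]\subset J$. Choose an affine function $\ell_1$ so that $Z:=U-V_1-\ell_1$ vanishes at $(y_1,S)$ and $(y_2,S)$, and let $M:=\max_{[y_1,y_2]}Z(\cdot,S)$. On the lateral sides of $[y_1,y_2]\times[0,S]$ we have $Z\le0$. On the bottom we have $Z\le M-c_0/2$ by \eqref{eq:rise}. The function $Z-\Gamma^{q-1}t$ is a difference of two solutions, and $\Gamma^{q-1}S=\xi$. Hence
\[
M-\xi\le\max\{0,M-c_0/2\}.
\]
As $\xi<c_0/2$, this means that $M\le\xi$.

Thus $U(\cdot,S)-V_1$ exceeds each of its chords over $J$ by at most $\xi$. It therefore lies within $\xi$ of its convex envelope on $J$. By \eqref{eq:qlarge} and \eqref{eq:Vi}, the function $U(\cdot,S)-\Gamma F(\cdot-1)$ is $\eta\rho^2/2$-convex on $J$. The claim follows, since $F(\rho y)=\rho^{2-\delta}F(y)$ and $\Gamma\rho^{2-\delta}\ge\rho^2$.
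\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
\textbf{Step 1:} Define $\lambda_0$ by $\lambda_0^{p-q}=\varepsilon_*$, let $z_0:=0$, and put
\[
r_j:=\rho^j,\qquad z_{j+1}:=z_j+r_j,\qquad\lambda_j:=\lambda_0(\Gamma\rho^{-\delta})^j,\qquad a_j(x):=(x-z_{j+1})^n+\varepsilon_*r_j^n.
\]
The intervals $[z_j-Ar_j,z_j+Ar_j]$ lie in $[-A,A]$ and shrink to a point $z_\infty$. Since $n=\delta(q-1)$, condition \eqref{eq:qlarge} gives
\[
\varepsilon_j:=\lambda_j^{p-q}r_j^{-n}=\varepsilon_*\big(\Gamma^{p-q}\rho^{-\delta(p-1)}\big)^j\le\varepsilon_* .
\]
Moreover, the numbers $\sigma_j:=\lambda_j^{2-q}r_j^{2-n}=\lambda_0^{2-q}(\Gamma^{2-q}\rho^{2-\delta})^j$ are summable.

Let $t_0:=0$ and $t_{j+1}:=t_j+\sigma_jS+h_j$, where $h_j\in(0,2^{-j}]$ will be chosen inductively. On $[t_j,t_j+\sigma_jS]$ set $a:=a_j$. On the following interval of length $h_j$, set $a:=(1-\chi)a_j+\chi a_{j+1}$. Here $\chi(t)$ increases smoothly from $0$ to $1$ and is constant near the endpoints. Then $T:=\lim t_j$ is finite. With $a(x,T):=(x-z_\infty)^n$, the function $a$ is a polynomial in $x$ with coefficients in $C([0,T])$. It is smooth and positive for $t<T$.

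\textbf{Step 2:} Let $\Omega:=(-2A,2A)$. Choose $U^0\in C^\infty(\overline\Omega)$ such that $U^0_{xx}>0$, $|U^0/\lambda_0-F|\le\eta$ on $[-A,A]$, and $(U^0_{xx})^{p-1}+a_0(U^0_{xx})^{q-1}$ is constant near each endpoint. We solve \eqref{eq:model} with the initial datum $U^0_x$ and with boundary values that are constant in time. The flux $\varphi:=u_x^{p-1}+au_x^{q-1}$ satisfies
\[
\varphi_t=c(x,t)\varphi_{xx}+a_tu_x^{q-1},\qquad\varphi_x(\pm2A,t)=0,
\]
where $c>0$ and $|a_tu_x^{q-1}|\le|a_t/a|\varphi$. By the maximum principle,
\begin{equation}\label{eq:flux}
\max_x|\log\varphi(\cdot,t)|\le\max_x|\log\varphi(\cdot,0)|+\int_0^t\max_x|a_t/a|\,d\tau.
\end{equation}
So on each $[0,t_j]$, the derivative $u_x$ stays in a compact subset of $(0,\infty)$, where the equation is uniformly parabolic. The classical theory \cite[Chapters V and VI]{LSU68} provides a smooth solution for $t<T$. The function $U:=U^0+\int_0^t\varphi\,d\tau$ satisfies $U_x=u$ and \eqref{eq:primitive}.

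Since $u$ is monotone in $x$, it is bounded by its boundary values. Let $\ell_2$ be the affine function with the same boundary values. Testing the equation with $u-\ell_2$ and using Young's inequality shows that $u\in W^H(\Omega_T)$.

\textbf{Step 3:} The function
\[
U_j(y,t):=\frac{U(z_j+r_jy,\,t_j+\sigma_jt)}{\lambda_jr_j^2}
\]
solves \eqref{eq:step} with $\varepsilon=\varepsilon_j$. We claim that the $h_j$ can be chosen so that $U_j(\cdot,0)-F$ is $\eta$-convex on $[-A,A]$ for every $j$. This is true for $j=0$. If it holds for $j$, then Lemma \ref{lem:step} and the identity $\lambda_{j+1}r_{j+1}^2=\Gamma\rho^{2-\delta}\lambda_jr_j^2$ show that
\[
y\mapsto\frac{U(z_{j+1}+r_{j+1}y,\,t_j+\sigma_jS)}{\lambda_{j+1}r_{j+1}^2}-F(y)
\]
is $\eta/2$-convex on $[-A,A]$. The transition from $a_j$ to $a_{j+1}$ adds to the integral in \eqref{eq:flux} an amount that is bounded independently of $h_j$. So $U_t=\varphi$ is bounded independently of $h_j$ during this transition. For small $h_j$, the function $U$ therefore changes by at most $\eta\lambda_{j+1}r_{j+1}^2/2$. This proves the claim.

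Consequently,
\[
U_j(A,0)+U_j(-A,0)-2U_j(0,0)\ge2F(A)-4\eta\ge1.
\]
Hence $\partial_y^2U_j(\cdot,0)\ge A^{-2}$ somewhere in $[-A,A]$. In the original variables,
\[
\max_{|x-z_j|\le Ar_j}u_x(x,t_j)\ge A^{-2}\lambda_j\to\infty,
\]
so $u_x$ is unbounded near $(z_\infty,T)$.
\end{proof}

\end{document}
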